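\documentclass[a4paper,oneside,leqno,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\restr}{\mathbin{\llcorner}}
\newcommand{\Ciso}{\mathsf C_d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\id}{id}
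\DeclareMathOperator{\Der}{D}

\title{An almost optimal isoperimetric inequality for varifolds\\ in Cartan--Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that rectifiable $d$-varifolds in a Cartan--Hadamard manifold
satisfy the Euclidean isoperimetric inequality, with the optimal
constant multiplied by $2^{-1/d}$. The codimension is arbitrary, the
multiplicity may be real, and the first variation is only required to be
a finite measure. Thus the best constant in the Michael--Simon inequality
is asymptotic to the Euclidean isoperimetric constant as $d\to\infty$,
uniformly over all ambient manifolds of this kind. The proof localizes
the weight measure by partitions of unity built from barycenters, and
compares two estimates for the information that such partitions carry.
\end{abstract}

\section{Introduction}

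We prove an isoperimetric inequality for rectifiable $d$-varifolds
$V=\mathbf v(S,\theta)$ in a Cartan--Hadamard manifold $\cN$, that is, a
complete simply connected Riemannian manifold of nonpositive sectional
curvature. Here $2\le d\le\dim\cN$. The weight measure $\mu=\|V\|$ has
finite mass $M>0$, and the first variation is a finite measure
$\delta V=-H\mu+\eta\sigma$, with $\sigma\perp\mu$ and $|\eta|=1$.
If $\theta\ge\theta_0>0$, Theorem~\ref{thm:isoperimetric} gives
\begin{equation}\label{eq:intro}
 \sigma(\cN)+\int|H|\dd\mu
 \ge 2^{-1/d}\,d\,\omega_d^{1/d}\,\frac{M}{\cH^d(S)^{1/d}}
 \ge 2^{-1/d}\,d\,\omega_d^{1/d}\,\theta_0^{1/d}M^{(d-1)/d}.
\end{equation}
Neither integrality nor second-order rectifiability is assumed, and no
lower curvature bound is needed. In every $\cN$, small disks show that the
coefficient cannot exceed $d\omega_d^{1/d}$; see
Corollary~\ref{cor:best-constant}. In particular, the volume of a compact
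minimal submanifold of $\cN$, of any codimension and topology, is at most
$2^{1/(d-1)}$ times that of the Euclidean $d$-ball with the same boundary
area. The corresponding Sobolev inequality is Corollary~\ref{cor:sobolev}.
One expects \eqref{eq:intro} to hold without the factor $2^{-1/d}$; we do
not prove this.

Inequalities of this type go back to Allard~\cite{Allard} and
Michael--Simon~\cite{MichaelSimon}; see Castillon~\cite{Castillon} for a
proof by optimal transport. In Euclidean space the optimal constant was
found by Almgren~\cite{Almgren} for mass-minimizing currents, by
Brendle~\cite{Brendle} for submanifolds of codimension at most two (see
also \cite{BrendleEichmair}), and by Han--Xu~\cite{HanXu} in codimensions
three and four. Santilli~\cite{Santilli}, whose paper is our starting
point, and Tsiamis~\cite{Tsiamis} extended Brendle's inequality to classes
of varifolds containing the integral ones. Brendle's constant tends to
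zero as the codimension grows. Sharp inequalities in arbitrary codimension
are available for $L^p$ norms of the gradient with $p\ge2$
\cite{BrendleLog,CaseMengesha,XuZhu}, but they do not control the measure
of a boundary.

In Cartan--Hadamard manifolds, the classical estimate for submanifolds is
that of Hoffman--Spruck~\cite{HoffmanSpruck}. Its constant is smaller than
$d\omega_d^{1/d}$ by a factor exponential in $d$. The sharp inequality for
domains, the Cartan--Hadamard conjecture, was recently proved in
dimensions up to nine by Chen--Ghomi--Wang~\cite{ChenGhomiWang} and in all
dimensions in \cite{OpenAI1}; see also \cite{ADNR}, and \cite{OpenAI2} for
sharp integral fillings. The proofs for domains use that the boundary of
an isoperimetric region has constant mean curvature in $\cN$. This fails
for a region inside a minimal submanifold of positive codimension. To our
knowledge, \eqref{eq:intro} is the first estimate in arbitrary codimension
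whose constant is asymptotically optimal as $d\to\infty$, even for minimal
submanifolds of $\R^N$. For $d=2$ it is weaker than Stone's bound
\cite{Stone} for minimal surfaces in $\R^N$.

Our argument uses no transport map. We split $\mu$ repeatedly by small
tilts, each centered at the barycenter of the piece being split
(Section~\ref{sec:localization}). The information gained is the integral
of the mean squared radius of the pieces. Rectifiability bounds this
information from above in terms of $\cH^d(S)$
(Section~\ref{sec:information}). The first variation bounds the radii from
below, by means of a vector field whose length is an exact distance
function (Section~\ref{sec:field}).

Several ingredients adapt known ideas. The splitting is a Riemannian form
of Eldan's stochastic localization \cite{Eldan,ChenEldan}, and
Theorem~\ref{thm:localization} is modeled on the formula of
Guo--Shamai--Verd\'u~\cite{GSV}. The two estimates are related to the
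inequalities of Efroimovich~\cite{Efroimovich} and van Trees
\cite{GillLevit}. The differentiation of a barycenter map follows
Besson--Courtois--Gallot~\cite{BCG}. Balanced normal coordinates also
serve as test functions in \cite{OpenAI1}, and passing to an extremal
region is familiar from Kleiner's work \cite{Kleiner}.

\subsection*{Notation}

We write $N=\dim\cN$, $\dist$ for the distance, $B_r(x)$ for open balls,
and $\log_p=\exp_p^{-1}:\cN\to T_p\cN$. The volume of the unit ball of
$\R^d$ is $\omega_d$. If $P\subset T_x\cN$ is a $d$-plane with orthonormal
basis $e_1,\dots,e_d$, then
$\Div_PZ=\sum_i\langle\nabla_{e_i}Z,e_i\rangle$, and $\nabla_P\varphi$ is
the projection of $\nabla\varphi$ onto $P$. For $P=T_xV$ we write
$\Div^V$ and $\nabla^V$. We always take $\theta>0$ on $S$ and set
\[
 \mu=\theta\cH^d\restr S,\qquad
 \delta V(Z)=\int\Div^VZ\dd\mu,\qquad
 \lambda=\|\delta V\|=|H|\mu+\sigma .
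\]
See \cite{Simon} for the basic theory. If $0\le\varphi\in C^1(\cN)$ and
$\varphi V$ denotes the varifold with multiplicity $\varphi\theta$, the
product rule gives
\begin{equation}\label{eq:product}
 \|\delta(\varphi V)\|\le\varphi\lambda+|\nabla^V\varphi|\,\mu .
\end{equation}

\section{Barycenters and localization}\label{sec:localization}
\subsection{Nonpositive curvature}

We use the following standard comparison facts; see for instance
\cite{Karcher}. The map $(p,x)\mapsto\log_px$ is smooth, and
\begin{equation}\label{eq:log}
 |\log_px|=\dist(p,x),\qquad |\log_px-\log_py|\le\dist(x,y).
\end{equation}
The function $f_p=\frac12\dist(\,\cdot\,,p)^2$ is smooth, with
\begin{equation}\label{eq:hessian}
 \nabla f_p(x)=-\log_xp,\qquad \Hess f_p\ge\id .
\end{equation}
Balls are convex, and the length of a Jacobi field is a convex function.
For a compactly supported probability measure $\alpha$, the function
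$\int f_p\dd\alpha(p)$ has a unique minimum point $b$, the
\emph{barycenter} of $\alpha$. It lies in every closed ball containing
$\spt\alpha$ and is characterized by
\begin{equation}\label{eq:barycenter}
 \int\log_bp\dd\alpha(p)=0 .
\end{equation}

\subsection{Partitions of unity}

Fix a closed ball $K\subset\cN$ and a Borel probability measure $\mu$ with
support in the interior of $K$. For $\tau\ge0$, a \emph{$\tau$-partition}
is a finite family $\rho=(\rho_j)$ of positive smooth functions on $K$
such that $\sum_j\rho_j=1$ and
\begin{equation}\label{eq:partition}
 \sum_j\frac{\rho_j(x)^2}{\rho_j(y)}\le\exp\bigl(\tau\dist(x,y)^2\bigr)
 \qquad(x,y\in K).
\end{equation}
The left side equals $1+\sum_j(\rho_j(x)-\rho_j(y))^2/\rho_j(y)$. Letting
$x\to y$, and then using Cauchy--Schwarz, we obtain in the interior of $K$
\begin{equation}\label{eq:fisher}
 \sum_j\frac{\Der\rho_j(e)^2}{\rho_j}\le\tau|e|^2,\qquad
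 \Bigl|\sum_jc_j\nabla\rho_j\Bigr|^2\le\tau\sum_jc_j^2\rho_j
\end{equation}
for all tangent vectors $e$ and real numbers $c_j$.

Put $m_j=\int\rho_j\dd\mu$. The \emph{information} of $\rho$ is
\[
 I(\rho)=\sum_j\int\rho_j\log\frac{\rho_j}{m_j}\dd\mu .
\]
We define
\[
 \cI(\tau)=\sup_\rho I(\rho),\qquad
 \cD(\tau)=\inf_{\rho,\,(p_j)}\ \sum_j\int\rho_j(x)\dist(x,p_j)^2\dd\mu(x),
\]
where $\rho$ ranges over all $\tau$-partitions and $p_j\in K$. The
function $\cD$ is bounded and nonincreasing.

\begin{theorem}[Localization]\label{thm:localization}
For every $T>0$,
\[
 \cI(T)\ge\frac12\int_0^T\cD(\tau)\dd\tau .
\]
\end{theorem}
\begin{proof}
Let $\varepsilon>0$ satisfy $\kappa:=\varepsilon\sqrt N\diam K<1$, and put
$\Delta=\varepsilon^2/(1-\kappa)$. Given a $\tau$-partition $\rho$, let
$p_j\in K$ be the barycenter of $\rho_j\mu/m_j$. Identify $T_{p_j}\cN$
isometrically with $\R^N$. For $\xi\in\{-1,1\}^N$ set
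\[
 a_{j,\xi}(x)=\varepsilon\langle\xi,\log_{p_j}x\rangle,\qquad
 \rho'_{j,\xi}=2^{-N}\rho_j\,(1+a_{j,\xi}).
\]
On $K$ we have $|a_{j,\xi}|\le\kappa$. Denote the average over $\xi$ by
$\mathbb E$. By \eqref{eq:log},
\[
 \mathbb E\,a_{j,\xi}=0,\qquad
 \mathbb E\,a_{j,\xi}(x)^2=\varepsilon^2\dist(x,p_j)^2,\qquad
 \mathbb E\bigl(a_{j,\xi}(x)-a_{j,\xi}(y)\bigr)^2\le\varepsilon^2\dist(x,y)^2 .
\]
The identity $(1+a)^2/(1+b)=1+2a-b+(a-b)^2/(1+b)$ therefore gives
\[
 \sum_\xi\frac{\rho'_{j,\xi}(x)^2}{\rho'_{j,\xi}(y)}
 \le\frac{\rho_j(x)^2}{\rho_j(y)}\bigl(1+\Delta\dist(x,y)^2\bigr).
\]
Hence $\rho'$ is a $(\tau+\Delta)$-partition.

By \eqref{eq:barycenter}, $\int\rho'_{j,\xi}\dd\mu=2^{-N}m_j$. Pair $\xi$
with $-\xi$ and use $(1+a)\log(1+a)+(1-a)\log(1-a)\ge a^2$ for $|a|<1$.
This yields
\begin{align*}
 I(\rho')-I(\rho)
 &=\sum_j\int\rho_j\,\mathbb E\bigl[(1+a_{j,\xi})\log(1+a_{j,\xi})\bigr]\dd\mu\\
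 &\ge\frac{\varepsilon^2}2\sum_j\int\rho_j\dist(\,\cdot\,,p_j)^2\dd\mu
 \ge\frac{1-\kappa}2\,\Delta\,\cD(\tau).
\end{align*}
For an integer $k\ge1$, choose $\varepsilon$ so that $\Delta=T/k$. Apply
the construction $k$ times, starting from the $0$-partition that consists
of the constant function $1$. Since $\cD$ is nonincreasing,
\[
 \cI(T)\ge\frac{1-\kappa}2\sum_{l=0}^{k-1}\Delta\,\cD(l\Delta)
 \ge\frac{1-\kappa}2\int_0^T\cD(\tau)\dd\tau .
\]
Finally, $\kappa\to0$ as $k\to\infty$.
\end{proof}

\section{Information and rectifiability}\label{sec:information}

In this section $V=\mathbf v(S,\theta)$ is a rectifiable $d$-varifold
whose weight $\mu$ is a probability measure supported in the interior of
$K$, and
\begin{equation}\label{eq:finite}
 \lambda(\cN)<\infty,\qquad \cH^d(S)<\infty .
\end{equation}
Let $\chi(t)=c_d(1-t^2)_+^2$, with $c_d$ chosen so that
$\int_{\R^d}\chi(|\xi|)\dd\xi=1$. Put
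\[
 \chi_r(x,y)=r^{-d}\chi\bigl(\dist(x,y)/r\bigr),\qquad
 \Theta_r(x)=\int\chi_r(x,y)\dd\mu(y).
\]
The function $\Theta_r$ is continuous and is positive on $\spt\mu$. We
call $y$ \emph{regular} if the images of $r^{-d}\mu$ under $r^{-1}\log_y$
converge weakly to $\theta(y)\cH^d\restr T_yV$ as $r\downarrow0$. By
rectifiability, $\mu$-almost every point is regular. At such a point
$\Theta_r(y)\to\theta(y)$.

\subsection{Averaged densities}

\begin{lemma}\label{lem:density}
The function $\log\theta$ is $\mu$-integrable, and there is $C_0<\infty$
such that, for $0<r\le1$,
\begin{equation}\label{eq:density}
 -\int\log\Theta_r\dd\mu-C_0r\lambda(\cN)
 \le-\int\log\theta\dd\mu\le\log\cH^d(S).
\end{equation}
\end{lemma}
\begin{proof}
Fix $x\in\spt\mu$ and $s>0$. Write $t=\dist(x,\,\cdot\,)/s$ and
$X=\chi(t)\nabla f_x$. By \eqref{eq:hessian} and $\chi'\le0$, we have
$\Div^VX\ge d\chi(t)+t\chi'(t)$. Also $|X|\le s\chi(t)$. Therefore
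\[
 \partial_s\Theta_s(x)=-s^{-d-1}\int\bigl(d\chi(t)+t\chi'(t)\bigr)\dd\mu
 \ge-s^{-d-1}\delta V(X)\ge-\int\chi_s(x,y)\dd\lambda(y).
\]
At regular points it follows that
\begin{equation}\label{eq:monotonicity}
 \bigl(\log\theta(x)-\log\Theta_r(x)\bigr)_+
 \le\int_0^r\!\!\int\frac{\chi_s(x,y)}{\Theta_s(x)}\dd\lambda(y)\dd s .
\end{equation}
Since $K$ is compact, there is $n_0$ such that each ball $B_s(y)$, with
$y\in K$ and $s\le1$, is a disjoint union of at most $n_0$ Borel sets $E$
of diameter at most $s/2$. For $x\in E$ we have
$\Theta_s(x)\ge s^{-d}\chi(1/2)\mu(E)$. Hence
\[
 \int\frac{\chi_s(x,y)}{\Theta_s(x)}\dd\mu(x)
 \le C_0:=\frac{n_0\,\chi(0)}{\chi(1/2)} .
\]
As $\spt\lambda\subset K$, the $\mu$-integral of \eqref{eq:monotonicity}
is at most $C_0r\lambda(\cN)$. In particular $(\log\theta)_+$ is
integrable. So is $(\log\theta)_-$, because $\theta(\log\theta)_-\le1$ and
$\cH^d(S)<\infty$. The first inequality in \eqref{eq:density} follows. The
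second is Jensen's inequality, since $\int\theta^{-1}\dd\mu=\cH^d(S)$.
\end{proof}

For a regular point $y$, let $\alpha_{y,r}$ be the image of the
probability measure $\chi(|\xi|)\cH^d\restr T_yV$ under
$\xi\mapsto\exp_y(r\xi)$. Put
\[
 \mu_{y,r}=\frac{\chi_r(\,\cdot\,,y)}{\Theta_r}\,\mu,\qquad
 e_r(y)=\sup_f\int f\dd(\mu_{y,r}-\alpha_{y,r}),
\]
where $f$ ranges over the functions $\overline{B_r(y)}\to[-1,1]$ with
$\Lip f\le1/r$. By Fubini's theorem,
$\int\mu_{y,r}(\cN)\dd\mu(y)=1$.

\begin{lemma}[Comparison with the tangent plane]\label{lem:tangent}
One has $\int e_r\dd\mu\to0$ as $r\downarrow0$.
\end{lemma}
\begin{proof}
Let
\[
 \mu'_{y,r}=\frac{\chi_r(\,\cdot\,,y)}{\max\{\Theta_r,\Theta_r(y)\}}\,\mu
 \le\mu_{y,r},
\]
and define $e'_r(y)$ like $e_r(y)$, with $\mu'_{y,r}$ in place of
$\mu_{y,r}$. Then $\mu'_{y,r}(\cN)\le1$ and $e'_r\le2$.

Let $y$ be regular. In the coordinates $\xi=r^{-1}\log_yx$, the metric
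$r^{-1}\dist$ converges locally uniformly to the Euclidean metric. Thus,
uniformly for $|\xi|\le1$,
\[
 \Theta_r(\exp_y(r\xi))\longrightarrow
 \theta(y)\int_{T_yV}\chi(|\xi-\zeta|)\dd\cH^d(\zeta)\le\theta(y).
\]
The inequality holds because $\chi$ is nonincreasing. Consequently the
denominator in $\mu'_{y,r}$ tends to $\theta(y)$ uniformly on $B_r(y)$,
and in these coordinates $\mu'_{y,r}$ converges weakly to
$\chi(|\xi|)\cH^d\restr T_yV$. The admissible functions $f$ are uniformly
bounded and equi-Lipschitz in these coordinates. Hence $e'_r(y)\to0$ and
$\mu'_{y,r}(\cN)\to1$. By dominated convergence,
\[
 \int e_r\dd\mu\le\int e'_r\dd\mu+1-\int\mu'_{y,r}(\cN)\dd\mu(y)
 \longrightarrow0 .\qedhere
\]
\end{proof}

\subsection{The upper bound}

We need the Euclidean logarithmic Sobolev inequality
\cite{Stam,Weissler}: if $f$ is a compactly supported probability density
on $\R^d$ and $\sqrt f$ is Lipschitz, then
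\begin{equation}\label{eq:lsi}
 \int f\log f\le\frac d2\log\Bigl(\frac1{2\pi ed}
 \int_{\{f>0\}}\frac{|\nabla f|^2}f\Bigr).
\end{equation}

\begin{theorem}[Information at small scales]\label{thm:information}
Under the assumptions of this section,
\[
 \limsup_{\tau\to\infty}\Bigl(\cI(\tau)-\frac d2\log\frac\tau{2\pi e}\Bigr)
 \le-\int\log\theta\dd\mu\le\log\cH^d(S).
\]
\end{theorem}
\begin{proof}
Fix $L\ge1$ and put $r=L/\sqrt\tau$. Take $\tau$ so large that $r\le1$ and
that $\overline{B_r(y)}$ lies in the interior of $K$ for all
$y\in\spt\mu$. Let $\rho$ be a $\tau$-partition. Below, $o(1)$ denotes a
quantity that tends to zero as $\tau\to\infty$, with $L$ fixed, and does
not depend on $\rho$. Regarding $\chi$ as a radial function on $\R^d$, set
\[
 E_\chi=\int_{\R^d}\chi\log\chi,\qquad
 F_\chi=\int_{\{\chi>0\}}\frac{|\nabla\chi|^2}\chi<\infty .
\]
For regular $y$ define
\[
 m_j^y=\int\rho_j\dd\alpha_{y,r},\qquad
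 i_y(x)=\sum_j\rho_j(x)\log\frac{\rho_j(x)}{m_j^y}.
\]

\medskip\noindent\emph{Step 1: reduction to balls of radius $r$.}
The numbers $q_j=\int m_j^y\dd\mu(y)$ are positive and have sum one. Hence
$\sum_jm_j\log(m_j/q_j)\ge0$, that is,
\[
 I(\rho)\le\sum_j\int\rho_j\log\frac{\rho_j}{q_j}\dd\mu .
\]
For $x\in\spt\mu$, consider the probability measure
$\pi_x=\Theta_r(x)^{-1}\chi_r(x,\,\cdot\,)\mu$. Since
$q_j\ge\int m_j^y\,\Theta_r(x)\chi_r(x,y)^{-1}\dd\pi_x(y)$, Jensen's
inequality gives
\[
 -\log q_j\le\int\Bigl(\log\frac{\chi_r(x,y)}{\Theta_r(x)}-\log m_j^y\Bigr)
 \dd\pi_x(y).
\]
Multiply by $\rho_j(x)$, sum over $j$, and integrate. Using
$\dd\pi_x(y)\dd\mu(x)=\dd\mu_{y,r}(x)\dd\mu(y)$, we find
\[
 I(\rho)\le-d\log r-\int\log\Theta_r\dd\mu+\int G_r\dd\mu
 +\int\!\!\int i_y\dd\mu_{y,r}\dd\mu(y),
\]
where $G_r(x)=\int\log\chi(\dist(x,y)/r)\dd\pi_x(y)$. We have
$G_r\le\log\chi(0)$, and $G_r\to E_\chi$ at regular points. Fatou's lemma
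and Lemma~\ref{lem:density} now yield
\begin{equation}\label{eq:step-one}
 I(\rho)\le-d\log r-\int\log\theta\dd\mu+E_\chi
 +\int\!\!\int i_y\dd\mu_{y,r}\dd\mu(y)+o(1).
\end{equation}

\medskip\noindent\emph{Step 2: passage to the tangent plane.}
Let $x\in\overline{B_r(y)}$. By \eqref{eq:partition} and the convexity of
$t\mapsto1/t$,
\[
 \sum_j\frac{\rho_j(x)^2}{m_j^y}\le e^{4L^2}.
\]
Jensen's inequality then gives $0\le i_y(x)\le4L^2$. Since
$\sum_j\nabla\rho_j=0$, we have
$\nabla i_y=\sum_j\log(\rho_j/m_j^y)\nabla\rho_j$. By \eqref{eq:fisher}
and the inequality $t(\log t)^2\le1+t^2$ for $t>0$,
\[
 |\nabla i_y|^2\le\tau\sum_j\rho_j\Bigl(\log\frac{\rho_j}{m_j^y}\Bigr)^2
 \le\frac{L^2}{r^2}\bigl(1+e^{4L^2}\bigr)
 \qquad\text{on }\overline{B_r(y)}.
\]
This ball is convex. So, with $C_L$ depending only on $L$,
\begin{equation}\label{eq:step-two}
 \int i_y\dd\mu_{y,r}\le\int i_y\dd\alpha_{y,r}+C_L\,e_r(y).
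\end{equation}

\medskip\noindent\emph{Step 3: the flat estimate.}
On the closed unit ball of $T_yV$ put
$\tilde\rho_j(\xi)=\rho_j(\exp_y(r\xi))$. By \eqref{eq:fisher},
$\sum_j|\nabla\tilde\rho_j|^2/\tilde\rho_j\le dL^2+o(1)$, uniformly in
$y\in\spt\mu$. The functions $g_j=\tilde\rho_j\chi/m_j^y$, extended by
zero, are probability densities on $T_yV$. Since
$\sum_j\tilde\rho_j=1$, they satisfy
\[
 \sum_jm_j^y\int g_j\log g_j=\int i_y\dd\alpha_{y,r}+E_\chi,\qquad
 \sum_jm_j^y\int\frac{|\nabla g_j|^2}{g_j}
 =F_\chi+\int\chi\sum_j\frac{|\nabla\tilde\rho_j|^2}{\tilde\rho_j}.
\]
Apply \eqref{eq:lsi} to each $g_j$ and use the concavity of the logarithm:
\begin{equation}\label{eq:step-three}
 \int i_y\dd\alpha_{y,r}+E_\chi
 \le\frac d2\log\frac{L^2+F_\chi/d}{2\pi e}+o(1).
\end{equation}
Combining \eqref{eq:step-one}--\eqref{eq:step-three} with
Lemma~\ref{lem:tangent} and $r=L/\sqrt\tau$, we arrive at
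\[
 \cI(\tau)\le\frac d2\log\frac\tau{2\pi e}-\int\log\theta\dd\mu
 +\frac d2\log\Bigl(1+\frac{F_\chi}{dL^2}\Bigr)+o(1).
\]
Let $\tau\to\infty$ and then $L\to\infty$.
\end{proof}

\section{The tangential divergence of a barycentric field}\label{sec:field}

Let $\rho$ be a $\tau$-partition and let $p_j\in K$. For $x$ in the
interior of $K$, let $U(x)$ be the barycenter of the measure with mass
$\rho_j(x)$ at $p_j$. Define
\begin{equation}\label{eq:field}
 Z(x)=-\log_xU(x),\qquad Q(x)=\sum_j\rho_j(x)\dist(x,p_j)^2 .
\end{equation}
By \eqref{eq:hessian} and the implicit function theorem, $U$ and $Z$ are
smooth.

\begin{lemma}\label{lem:barycenter-map}
For orthonormal vectors $e_1,\dots,e_d\in T_x\cN$,
\[
 \sum_i|\Der U(e_i)|^2+\tau|Z(x)|^2\le\tau Q(x).
\]
\end{lemma}
\begin{proof}
Put $w_j=\log_{U(x)}p_j$. Covariant differentiation of
$\sum_j\rho_j\,(\nabla f_{p_j})\circ U=0$ gives
\[
 \Bigl(\sum_j\rho_j(x)\Hess f_{p_j}(U(x))\Bigr)\Der U(e)
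 =\sum_j\Der\rho_j(e)\,w_j .
\]
The operator in parentheses is symmetric and at least $\id$. So, if
$(u_k)$ is an orthonormal basis of $T_{U(x)}\cN$, \eqref{eq:fisher}
implies
\[
 \sum_i|\Der U(e_i)|^2
 \le\sum_k\Bigl|\sum_j\langle w_j,u_k\rangle\nabla\rho_j\Bigr|^2
 \le\tau\sum_j\rho_j(x)|w_j|^2 .
\]
On the other hand, \eqref{eq:log} and $\sum_j\rho_j(x)w_j=0$ give
\[
 Q(x)\ge\sum_j\rho_j(x)\,|w_j-\log_{U(x)}x|^2
 =\sum_j\rho_j(x)|w_j|^2+|Z(x)|^2 .\qedhere
\]
\end{proof}

In Euclidean space $\nabla_eZ=e-\Der U(e)$. In general $\nabla Z$ involves
Hessians of distance functions, for which we have no upper bound. The next
lemma shows that the two components of $\nabla_eZ$ that we need obey the
Euclidean estimates.

\begin{lemma}\label{lem:jacobi}
For every $e\in T_x\cN$ there is $b\in T_x\cN$ such that
\[
 |b|\le|\Der U(e)|,\qquad
 \langle\nabla_eZ,e\rangle\ge\langle e-b,e\rangle,\qquad
 \langle\nabla_eZ,Z\rangle=\langle e-b,Z\rangle .
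\]
\end{lemma}
\begin{proof}
If $Z(x)=0$, then $\nabla_eZ=e-\Der U(e)$ and we take $b=\Der U(e)$.
Otherwise let $\ell=|Z(x)|$, and let $\gamma:[0,1]\to\cN$ be the geodesic
from $x$ to $U(x)$, so that $\gamma'(0)=-Z(x)$. Moving $x$ in the
direction $e$ produces a Jacobi field $J$ along $\gamma$ with
\[
 J(0)=e,\qquad J(1)=\Der U(e),\qquad J'(0)=-\nabla_eZ .
\]
Write $J=a\gamma'/\ell+J^\perp$, with $J^\perp\perp\gamma'$. Then $a$ is
affine and $J^\perp$ is a Jacobi field, so $|J^\perp|$ is convex. Hence
\begin{align*}
 \langle\nabla_eZ,Z\rangle&=\ell\,\bigl(a(1)-a(0)\bigr),\\
 \langle\nabla_eZ,e\rangle
 &\ge a(0)\bigl(a(0)-a(1)\bigr)
 +|J^\perp(0)|\bigl(|J^\perp(0)|-|J^\perp(1)|\bigr).
\end{align*}
It suffices to take
\[
 b=a(1)\frac{\gamma'(0)}\ell+|J^\perp(1)|\frac{J^\perp(0)}{|J^\perp(0)|},
\]
with the second summand omitted when $J^\perp(0)=0$.
\end{proof}

\begin{theorem}[Pointwise divergence estimate]\label{thm:field}
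Let $x$ be an interior point of $K$, let $P\subset T_x\cN$ be a $d$-plane,
and let $0<\beta<1$. Then, at $x$,
\begin{equation}\label{eq:pointwise-simple}
 \tau Q\ge\beta(2-\beta)d-2\beta\Div_PZ+\tau|Z|^2 .
\end{equation}
Moreover, for every $c>0$,
\begin{equation}\label{eq:pointwise}
 \tau Q\ge\beta(2-\beta)d-\beta(1-\beta)-2\beta\Div_PZ
 +\Bigl(\tau-\frac\beta{c^2}\Bigr)|Z|^2
 +\frac\beta c\,\bigl|\nabla_P|Z|^2\bigr| .
\end{equation}
\end{theorem}
\begin{proof}
Choose an orthonormal basis $e_1,\dots,e_d$ of $P$, and let $b_i$ be the
vector given by Lemma~\ref{lem:jacobi} for $e=e_i$. Put
$\varepsilon=(\sum_i|b_i-\beta e_i|^2)^{1/2}$. Since
$\sum_i\langle b_i,e_i\rangle\ge d-\Div_PZ$,
\[
 \sum_i|b_i|^2=\varepsilon^2+2\beta\sum_i\langle b_i,e_i\rangle-\beta^2d
 \ge\varepsilon^2+\beta(2-\beta)d-2\beta\Div_PZ .
\]
Lemma~\ref{lem:barycenter-map} therefore gives
\begin{equation}\label{eq:with-remainder}
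 \tau Q\ge\beta(2-\beta)d-2\beta\Div_PZ+\tau|Z|^2+\varepsilon^2,
\end{equation}
which contains \eqref{eq:pointwise-simple}. Next, writing
$e_i-b_i=(1-\beta)e_i-(b_i-\beta e_i)$, we get
\[
 \bigl|\nabla_P|Z|^2\bigr|
 =2\Bigl(\sum_i\langle e_i-b_i,Z\rangle^2\Bigr)^{1/2}
 \le2|Z|\,(1-\beta+\varepsilon).
\]
With $z=|Z|/c$, it follows that
\begin{align*}
 \varepsilon^2+\frac\beta{c^2}|Z|^2-\frac\beta c\bigl|\nabla_P|Z|^2\bigr|
 &\ge\varepsilon^2+\beta z^2-2\beta z(1-\beta+\varepsilon)\\
 &=(\varepsilon-\beta z)^2+\beta(1-\beta)(z^2-2z)\ge-\beta(1-\beta).
\end{align*}
Together with \eqref{eq:with-remainder}, this is \eqref{eq:pointwise}.
\end{proof}

\begin{remark}\label{rem:lsi}
When $\sigma=0$ and $H\in L^2(\mu)$, the method gives a sharp inequality.
Let $V$ be as in Section~\ref{sec:information} and put
$F=\int|H|^2\dd\mu$. Then $F>0$, since $\delta V(\nabla f_p)\ge d$.
Integrating \eqref{eq:pointwise-simple} and completing the square, we get
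$\tau\cD(\tau)\ge\beta(2-\beta)d-\beta^2F/\tau$. The choice
$\beta=d\tau/(F+d\tau)$ gives $\cD(\tau)\ge d^2/(F+d\tau)$.
Theorems~\ref{thm:localization} and~\ref{thm:information} then imply
\[
 \int\log\theta\dd\mu\le\frac d2\log\Bigl(\frac1{2\pi ed}\int|H|^2\dd\mu\Bigr).
\]
This is a varifold version of the sharp logarithmic Sobolev inequality for
submanifolds; compare \cite{BrendleLog,ChenMa}. The additional term in
\eqref{eq:pointwise} is what allows a singular first variation.
\end{remark}

\section{The isoperimetric inequality}\label{sec:isoperimetric}

For $d\ge2$ define
\begin{equation}\label{eq:constant}
 \varepsilon_d=\int_0^1\frac{1-t}{1+td}\dd t,\qquad
 \gamma_d=\frac{(2\pi e)^{d/2}\,e^{-(1+\varepsilon_d)/2}}
 {\omega_d\,(d+1)^{(d+1)/2}},\qquad
 \Ciso=\gamma_d^{1/d}\,d\,\omega_d^{1/d}.
\end{equation}

\begin{theorem}[Isoperimetric inequality in nonpositive curvature]
\label{thm:isoperimetric}
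Let $\cN$ be a Cartan--Hadamard manifold and $2\le d\le\dim\cN$. Let
$V=\mathbf v(S,\theta)$ be a rectifiable $d$-varifold in $\cN$ with
\[
 0<M:=\|V\|(\cN)<\infty,\qquad \|\delta V\|(\cN)<\infty .
\]
Then
\begin{equation}\label{eq:main}
 \|\delta V\|(\cN)\ge\Ciso\,\frac M{\cH^d(S)^{1/d}},
 \qquad\text{and}\qquad \Ciso>2^{-1/d}\,d\,\omega_d^{1/d}.
\end{equation}
If $\theta\ge\theta_0>0$ almost everywhere, then
\begin{equation}\label{eq:main-density}
 \|\delta V\|(\cN)\ge\Ciso\,\theta_0^{1/d}M^{(d-1)/d}.
\end{equation}
\end{theorem}

Before the proof, we change the multiplicity so that the first variation
satisfies a trace inequality. We use Ekeland's principle \cite{Ekeland} in
the following form. Let $\Phi$ be a lower semicontinuous function from a
complete metric space $(\mathcal X,\varrho)$ to $[0,\infty]$, let
$\Phi(x_0)<\infty$, and let $\varepsilon>0$. Then there is $x$ with
$\Phi(x)\le\Phi(x_0)$ and $\Phi(x')\ge\Phi(x)-\varepsilon\varrho(x,x')$
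for all $x'$.

\begin{lemma}[An almost extremal multiplicity]\label{lem:trace}
Let $V$ be as in Theorem~\ref{thm:isoperimetric}, with $S$ bounded, and
let $h>\|\delta V\|(\cN)/M$. There is a rectifiable varifold
$W=\mathbf v(S',\vartheta)$, with $S'\subset S$, such that $\mu=\|W\|$ is
a probability measure and $\lambda=\|\delta W\|$ satisfies
\begin{equation}\label{eq:trace}
 \lambda(\cN)\le h,\qquad
 \int\varphi\dd\lambda\le h\int\varphi\dd\mu+\int|\nabla^W\varphi|\dd\mu
 \quad\bigl(0\le\varphi\in C_c^1(\cN)\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal X$ be the closed subset of $L^1(\cH^d\restr S)$ consisting
of the nonnegative functions with integral one. For
$\vartheta\in\mathcal X$, let $\Phi(\vartheta)$ be the total first
variation of $\mathbf v(\{\vartheta>0\},\vartheta)$. This is a supremum of
continuous linear functionals of $\vartheta$, so it is lower
semicontinuous. Apply Ekeland's principle with $x_0=\theta/M$ and
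$2\varepsilon=h-\|\delta V\|(\cN)/M$. We obtain $\vartheta\in\mathcal X$
with $\Phi(\vartheta)+2\varepsilon\le h$. Let $W$ be the corresponding
varifold, so that $\lambda(\cN)=\Phi(\vartheta)\le h$.

Given $\varphi$, put $\bar\varphi=\int\varphi\dd\mu$. For $t>0$ with
$t\sup\varphi<1$, the function
$\vartheta_t=(1-t\varphi)\vartheta/(1-t\bar\varphi)$ belongs to
$\mathcal X$, and
\[
 (1-t\bar\varphi)\,\|\vartheta_t-\vartheta\|_{L^1}
 =t\int|\varphi-\bar\varphi|\dd\mu\le2t\bar\varphi .
\]
By \eqref{eq:product} and the choice of $\vartheta$,
\[
 \Phi(\vartheta)-t\int\varphi\dd\lambda+t\int|\nabla^W\varphi|\dd\mu
 \ge(1-t\bar\varphi)\,\Phi(\vartheta_t)
 \ge(1-t\bar\varphi)\,\Phi(\vartheta)-2\varepsilon t\bar\varphi .
\]
Cancel $\Phi(\vartheta)$ and divide by $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isoperimetric}]
\emph{Step 1: reductions.}
Inequality \eqref{eq:main-density} follows from \eqref{eq:main}, because
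$\cH^d(S)\le M/\theta_0$. To prove \eqref{eq:main}, we may assume
$\cH^d(S)<\infty$. Fix $o\in\cN$ and put
$\varphi_R=(1-\dist(o,\,\cdot\,)^2/R^2)_+^2$. As $R\to\infty$, the mass of
$\varphi_RV$ tends to $M$. By \eqref{eq:product}, its total first
variation is at most $\|\delta V\|(\cN)+4M/R$. It therefore suffices to
treat bounded $S$.

Fix $h>\|\delta V\|(\cN)/M$, and take $W$, $\mu$, $\lambda$ from
Lemma~\ref{lem:trace}. Choose a closed ball $K$ whose interior contains
$\spt\mu$, and let $\cI$ and $\cD$ be the functions associated with $\mu$.
Theorems~\ref{thm:localization} and~\ref{thm:information}, the latter
applied to $W$, give
\begin{equation}\label{eq:upper}
 \int_0^T\cD(\tau)\dd\tau\le d\log\frac T{2\pi e}+2\log\cH^d(S)+o(1)
 \qquad(T\to\infty).
\end{equation}

\medskip\noindent\emph{Step 2: a lower bound for $\cD$.}
For $0<s<d$ set
\[
 \beta=1-\frac sd,\qquad c=\frac sh,\qquad
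 \tau=\tau(s)=\frac\beta{c^2}+\frac{\beta h}c
 =h^2\,\frac{(d-s)(1+s)}{d\,s^2}.
\]
Take any $\tau$-partition and any points $p_j\in K$, and define $Z$ and
$Q$ by \eqref{eq:field}. After multiplication by a cutoff equal to one
near $\spt\mu$, the field $Z$ is admissible in the first variation and the
function $|Z|^2$ is admissible in \eqref{eq:trace}. Hence
\begin{align*}
 2\int\Div^WZ\dd\mu\le2\int|Z|\dd\lambda
 &\le c\,\lambda(\cN)+\frac1c\int|Z|^2\dd\lambda\\
 &\le s+\frac hc\int|Z|^2\dd\mu
 +\frac1c\int\bigl|\nabla^W|Z|^2\bigr|\dd\mu .
\end{align*}
Integrate \eqref{eq:pointwise} with $P=T_xW$ and insert this estimate.
Since $\tau-\beta/c^2=\beta h/c$, all terms containing $Z$ cancel, and we
are left with
\[
 \tau\int Q\dd\mu\ge\beta\bigl[(2-\beta)d-(1-\beta)-s\bigr]
 =\beta\Bigl(d-\frac sd\Bigr).
\]
Taking the infimum over partitions and points,
\begin{equation}\label{eq:lower}
 \tau(s)\,\cD(\tau(s))\ge(d-s)\Bigl(1-\frac s{d^2}\Bigr)\qquad(0<s<d).
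\end{equation}

\medskip\noindent\emph{Step 3: integration over all scales.}
The function $\tau(s)$ is a decreasing bijection from $(0,d)$ onto
$(0,\infty)$, and
\[
 -(d-s)\frac{\tau'(s)}{\tau(s)}=\frac{2d}s-\frac{d+1}{1+s}
 =\frac1s\Bigl(d+\frac{d-s}{1+s}\Bigr).
\]
Define $s_T$ by $\tau(s_T)=T$. As $T\to\infty$, we have $s_T\to0$ and
$Ts_T^2\to h^2$. By \eqref{eq:lower},
\begin{align*}
 \int_0^T\cD(\tau)\dd\tau
 &\ge\int_{s_T}^d\Bigl(\frac{2d}s-\frac{d+1}{1+s}\Bigr)\dd s
 -\frac1{d^2}\int_0^d\Bigl(d+\frac{d-s}{1+s}\Bigr)\dd s\\
 &=d\log\frac{d^2T}{h^2}-(d+1)\log(d+1)-1-\varepsilon_d+o(1).
\end{align*}
Compare this with \eqref{eq:upper}. The terms $d\log T$ cancel, and in the
limit
\[
 2\log\cH^d(S)+2d\log\frac hd
 \ge d\log(2\pi e)-(d+1)\log(d+1)-1-\varepsilon_d
 =2\log(\gamma_d\omega_d).
\]
Thus $h\ge\Ciso\,\cH^d(S)^{-1/d}$. Letting
$h\downarrow\|\delta V\|(\cN)/M$ proves the first inequality in
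\eqref{eq:main}.

\medskip\noindent\emph{Step 4: the size of $\gamma_d$.}
It remains to check that $\gamma_d>1/2$. The numbers $\varepsilon_d$
decrease with $d$, and $\varepsilon_2=(3\log3-2)/4<1/3$. For $d=2$ this
gives $\gamma_2^2>\frac4{27}e^{2/3}>0.28$. For $d\ge3$, Stirling's
inequality gives $\omega_d\le(2\pi e/d)^{d/2}(\pi d)^{-1/2}$. Since
$(1+1/d)^{d+1}$ decreases with $d$,
\[
 \gamma_d^2\ge\pi\Bigl(1+\frac1d\Bigr)^{-(d+1)}e^{-1-\varepsilon_d}
 \ge\pi\Bigl(\frac34\Bigr)^4e^{-4/3}>0.26 .
\]
In both cases $\gamma_d^2>1/4$.
\end{proof}

\begin{corollary}[Asymptotic optimality]\label{cor:best-constant}
Let $\mathsf C(\cN,d)$ be the largest constant that can replace $\Ciso$ in
\eqref{eq:main-density}, for a given Cartan--Hadamard manifold $\cN$ with
$\dim\cN\ge d\ge2$. Then
\[
 1-\frac{\log2}d<2^{-1/d}<\frac{\mathsf C(\cN,d)}{d\,\omega_d^{1/d}}\le1 .
\]
\end{corollary}
\begin{proof}
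The lower bound is Theorem~\ref{thm:isoperimetric}. For the upper bound,
take the image under $\exp_p$ of the ball of radius $r$ in a
$d$-dimensional subspace of $T_p\cN$, with multiplicity $\theta_0$. As
$r\downarrow0$, its mass is $\theta_0\omega_dr^d(1+o(1))$ and its mean
curvature stays bounded. Hence its total first variation is
$\theta_0d\omega_dr^{d-1}(1+o(1))$.
\end{proof}

\begin{corollary}[Michael--Simon inequality]\label{cor:sobolev}
Let $\Sigma$ be a compact $d$-dimensional manifold, $d\ge2$, possibly with
boundary, smoothly immersed in a Cartan--Hadamard manifold with mean
curvature vector $H$. For every nonnegative smooth function $f$ on
$\Sigma$,
\[
 \int_\Sigma\bigl(|\nabla^\Sigma f|+f|H|\bigr)+\int_{\partial\Sigma}f
 \ge2^{-1/d}\,d\,\omega_d^{1/d}
 \Bigl(\int_\Sigma f^{d/(d-1)}\Bigr)^{(d-1)/d}.
\]
In particular, if $H=0$, then
$2\,|\partial\Sigma|^d\ge d^d\omega_d\,|\Sigma|^{d-1}$.
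\end{corollary}
\begin{proof}
By Sard's theorem, almost every $t>0$ is a regular value of both $f$ and
$f|_{\partial\Sigma}$. For such $t$, the immersion of $\Sigma_t=\{f>t\}$
defines an integral varifold of mass $|\Sigma_t|$. The divergence theorem
on $\Sigma_t$ and \eqref{eq:main-density}, with $\theta_0=1$, give
\[
 |\{f=t\}|+|\partial\Sigma\cap\{f>t\}|+\int_{\Sigma_t}|H|
 \ge\Ciso\,|\Sigma_t|^{(d-1)/d}.
\]
Integrate in $t$. Use the coarea formula on the left, and on the right
Minkowski's integral inequality
$\|f\|_{L^{d/(d-1)}}\le\int_0^\infty|\Sigma_t|^{(d-1)/d}\dd t$. The last
assertion is the case $f=1$.
\end{proof}

\end{document}
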